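\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\title{Sasaki-Einstein Metrics as Limits of Canonical Point Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Ding}{Ding}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\dist}{dist}
\newcommand{\PSH}{\mathrm{PSH}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fk}{\mathfrak{k}}

\begin{document}
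\begin{abstract}
We prove that the canonical point processes of a K\"ahler-Einstein log Fano pair converge to the K\"ahler-Einstein metric and satisfy a large deviation principle, with no restriction on the automorphism group. This convergence was conjectured by Berman, by Berman, Collins and Persson for quasi-regular Sasaki-Einstein manifolds, and by Andreasson, Berman and Svensson in the presence of vector fields. Replacing the Slater determinant by a mixed discriminant, we also obtain irregular Sasaki-Einstein metrics and K\"ahler-Ricci solitons as limits of explicit integrals.
\end{abstract}
\maketitle

\section{Introduction and Statement of Results}

Sasaki-Einstein manifolds supply the backgrounds of the AdS/CFT correspondence, and much of the work in Sasaki geometry has been directed at constructing them. The first irregular examples were written down by Gauntlett, Martelli, Sparks and Waldram \cite{GMSW}, and the toric case was solved by Futaki, Ono and Wang \cite{FOW}. In search of a general method, Smoczyk, Wang and Zhang \cite{SWZ} introduced the Sasaki-Ricci flow, along which Collins established Perelman's estimates \cite{C1} and a uniform Sobolev inequality \cite{C2}. Existence was eventually shown to be equivalent to K-stability by Collins and Sz\'ekelyhidi \cite{CS}. Thus the graded coordinate ring of the cone decides whether the metric exists, and determines it up to automorphisms. One would like a formula for the metric in terms of this ring. For K\"ahler-Einstein metrics Berman proposed such a formula: the volume form should be the limiting distribution of $N$ random points, whose law is a power of the Slater determinant of the pluri-(anti)canonical sections. He proved this when the curvature is negative \cite{B1}, and conjectured it for Fano manifolds without vector fields \cite{B2}. Berman, Collins and Persson \cite{BCP} made the corresponding conjecture for quasi-regular Sasaki-Einstein metrics, where it says that the supergravity background emerges from a canonical state of the dual gauge theory. Andreasson, Berman and Svensson \cite{ABS} extended the conjecture to arbitrary automorphism groups by conditioning on a moment map. In positive curvature the power of the determinant is negative, so the points attract each other and the total mass may be infinite. Its finiteness is a question about log canonical thresholds \cite{FO}. As Berman stresses in \cite{B3}, the convergence is a separate analytic problem. He solves it there for log Fano curves, and in higher dimensions reduces it to either of two unproved hypotheses. The purpose of this paper is to prove the convergence in all dimensions, in a form which also covers irregular Reeb fields.

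To treat all cases at once we work on a log Fano pair $(X,\Delta)$. That is, $X$ is a normal projective variety of dimension $n\geq1$, the $\mathbb{Q}$-divisor $\Delta$ is effective, the pair is klt, and $L=-(K_X+\Delta)$ is ample. Let $T$ be a compact torus, possibly trivial, acting effectively on $(X,\Delta)$, and let $g$ be a smooth positive function on the moment polytope of $L$. The relevant canonical metrics are the \emph{$g$-solitons} of \cite{BWN,HL}, recalled in \S2. These are K\"ahler-Einstein metrics when $T$ is trivial, and K\"ahler-Ricci solitons when $g$ is exponential. They describe Sasaki-Einstein metrics when $g=\ell^{-n-2}$ with $\ell$ affine.

Let $k$ run over the multiples of a fixed $k_0$ for which $k_0L$ is Cartier, and decompose $R_k=H^0(X,kL)=\bigoplus_\alpha R_{k,\alpha}$ into weight spaces. Put $n_\alpha=1$ if $T$ is trivial and $n_\alpha=\lceil kg(\alpha/k)\rceil$ otherwise. Let $V_1,V_2,\dots$ be a list in which each $R_{k,\alpha}$ occurs $n_\alpha$ times, let $(s_{b,i})_i$ be a basis of $V_b$, and set $N=\sum_b\dim V_b$. Define
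\begin{equation}\label{D}
D(x_1,\dots,x_N)=\sum_{(I_b)}\ \prod_b\left|\det\big(s_{b,i}(x_j)\big)_{i,\ j\in I_b}\right|^2,
\end{equation}
where the sum is over the partitions of $\{1,\dots,N\}$ into sets $I_b$ with $|I_b|=\dim V_b$. When $T$ is trivial, $D$ is the squared norm of the Slater determinant. When $X$ is toric it is a permanent, as in \cite{B4}. The norms are taken with respect to a smooth metric $h$ on $L$ whose curvature $\omega$ is K\"ahler. This metric defines a measure $\nu$ on $X$, and we scale $h$ so that $\nu(X)=1$. The \emph{canonical measure} on $X^N$ is
\begin{equation*}
\nu^{(k)}=D^{-1/k}\,\nu^{\otimes N}.
\end{equation*}
Up to a constant factor it depends neither on $h$ nor on the bases. We fix the constant by taking the bases orthonormal in $L^2(\nu)$.

Let $G$ be the identity component of the centralizer of $T$ in $\mathrm{Aut}(X,\Delta)$. If a $g$-soliton exists then $G$ is reductive. Choose a maximal compact subgroup $K\subset G$, take $h$ to be $K$-invariant, and let $m:X\to\fk^*$ be its moment map. Denote by $\cP$ the space of probability measures on $X$, with the weak topology, and set
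\begin{equation*}
m(\mu)=\int_X m\,d\mu,\qquad \cP_0=\{\mu\in\cP:m(\mu)=0\},\qquad \delta_N(x)=\frac1N\sum_{j=1}^N\delta_{x_j}.
\end{equation*}
Following \cite{ABS}, we condition $\nu^{(k)}$ on the vanishing of $m(\delta_N)$. Precisely, let $\nu_0^{(k)}$ be the Gelfand-Leray measure induced by $\nu^{(k)}$ on the regular part of $\{m(\delta_N)=0\}$. Let $Z_k$ be its total mass, and put $\mathbb{P}_k=\nu_0^{(k)}/Z_k$. If $G$ is trivial then $\nu_0^{(k)}=\nu^{(k)}$ and $\cP_0=\cP$. Finally, a configuration with $D(x)>0$ determines the $\omega$-psh function
\begin{equation}\label{ux}
u_x(y)=\frac1k\log D(x_1,\dots,x_{N-1},y)-c(x),
\end{equation}
where $c(x)$ is chosen so that $\int u_x\,d\nu=0$. We write $F$ for the free energy~(\ref{F}), which is the Mabuchi functional regarded as a function of the volume form. We shall prove

\begin{Theorem}\label{main}
Suppose that $(X,\Delta)$ admits a $g$-soliton. Then there is exactly one $g$-soliton $he^{-v_*}$ with $\int v_*\,d\nu=0$ whose measure $\mu_*=e^{-v_*}\nu/\int e^{-v_*}d\nu$ lies in $\cP_0$. For large $k$ we have $0<Z_k<\infty$, and the following hold as $k\to\infty$.
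\begin{enumerate}
\item The laws of $\delta_N$ under $\mathbb{P}_k$ satisfy a large deviation principle on $\cP_0$ with speed $N$ and rate function $F-F(\mu_*)$, which vanishes only at $\mu_*$. In particular $\delta_N\to\mu_*$ in probability, exponentially fast. Moreover,
\begin{equation*}
\lim_{k\to\infty}-\frac1N\log Z_k=F(\mu_*)=\inf_{\cP}F.
\end{equation*}
\item The random function $u_x$ converges to $v_*$ in $L^1(\nu)$, in probability. The $\omega$-psh functions $v_k=\int u_x\,d\mathbb{P}_k(x)$ converge to $v_*$ in $L^1(\nu)$.
\item If $G$ is trivial, the one-point marginal $\rho_k\nu$ of $\mathbb{P}_k$ converges to $\mu_*$ in total variation, and $\rho_k$ is bounded below by a positive constant independent of $k$.
\end{enumerate}
\end{Theorem}

Now let $S$ be a compact Sasaki-Einstein manifold of dimension $2n+1$, with Reeb field $\xi$ and affine cone $Y$. The quotient of $Y\setminus\{0\}$ by a quasi-regular Reeb field near $\xi$ gives data $(X,\Delta,T,g)$ as above; see \S6. The metric $he^{-v_k}$ of Theorem~\ref{main} defines a unit circle bundle in $Y$. Let $r_k$ be the function which equals $1$ on this set and is homogeneous of degree one under the dilations associated with $\xi$.

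\begin{Theorem}\label{sasaki}
Let $S$ be any compact Sasaki-Einstein manifold, possibly irregular. Then $r_k\to r$ in $L^p_{loc}(Y)$ for all $p<\infty$, where $r$ is the radial function of the Ricci-flat cone metric, pulled back by an automorphism of $(Y,\xi)$. In particular $dd^cr_k^2\to dd^cr^2$ as currents.

If $\mathrm{Aut}(Y,\xi)$ is one-dimensional, then the empirical measures and the one-point measures of the canonical ensembles of \cite{BCP} converge to the normalized Sasaki-Einstein volume form, and the radial functions defined by the one-point measures converge in $L^p_{loc}$ to a multiple of $r$.
\end{Theorem}

Our hypothesis throughout is that the metric exists. We do not address whether finiteness of $Z_k$ alone forces existence; under a uniform version of finiteness, K-stability is known from \cite{FO}.

The lower bound in the large deviation principle follows Berman's argument, and rests on an upper bound for $D$. The difficulty is the upper bound, since $D$ vanishes at configurations which approximate any given measure. We write $D^{1/k}$ as a product of $N$ factors $e^{\phi_j(x_j)}$, where the function $\phi_j$ depends only on $x_1,\dots,x_{j-1}$ and on an auxiliary Hermitian norm. The $\phi_j$ decrease with $j$, and the last one is $u_x$ up to a constant. Hence a norm adapted to $u_x$ controls all the factors at once. This norm depends on the whole configuration, which would prevent us from integrating one variable at a time. However, it can be chosen from a countable family, independent of $k$, which is sparse enough that summing over it costs only a bounded factor. The paper is organized as follows. In \S2 we collect the pluripotential theory we need. In \S3 we construct the countable family. In \S4 we study the norms and the factorization of $D$. Theorem~\ref{main} is proved in \S5, and Theorem~\ref{sasaki} in \S6.

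\section{Background}

Our references for this section are \cite{BBEGZ} when $g$ is constant, and \cite{BWN,HL} in general. Constants $C,c>0$ may change from line to line, and never depend on $k$. Note that $N\to\infty$ and $\log N=o(k)$.

Let $\PSH$ be the set of $T$-invariant $\omega$-psh functions on $X$. Let $\cB$ be the subset of bounded functions, and $\cH$ the subset of smooth functions $v$ for which $\omega_v=\omega+dd^cv$ is K\"ahler. Every element of $\PSH$ is a decreasing limit of elements of $\cH$, by \cite{CGZ} and averaging over $T$. We write $\dist(u,v)$ for the $L^1(\nu)$ distance between $u$ and $v$ after both are normalized to have mean zero. It makes $\PSH/\mathbb{R}$ a compact metric space.

Fix a log resolution $\tilde X\to X$ and a smooth volume form $dV$ on $\tilde X$. The klt condition gives $\nu=f_\nu\,dV$ with $f_\nu\in L^p$ for some $p>1$, and a small negative power of $f_\nu$ is integrable. By the submean inequality for a small power of $|s|$ and H\"older's inequality, $\nu$ has the Bernstein-Markov property: for each continuous $v$,
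\begin{equation}\label{BM}
\|s\|_v^2:=\sup_X|s|^2e^{-kv}\leq e^{o(k)}\int_X|s|^2e^{-kv}d\nu,\qquad s\in R_k.
\end{equation}

Automorphisms lift canonically to $L$. For $\sigma\in G$ define $u_\sigma$ by $\sigma^*h=he^{-u_\sigma}$, so that $\sigma^*\nu=e^{-u_\sigma}\nu$. The action on potentials is $\sigma\cdot v=\sigma^*v+u_\sigma$. The moment map is given by
\begin{equation*}
2\langle m,\zeta\rangle=\frac{d}{dt}\Big|_{t=0}u_{\exp(it\zeta)},\qquad\zeta\in\fk.
\end{equation*}
The same formula, with $he^{-v}$ in place of $h$, defines the moment map $m^T_v$ of $T$ for $v\in\cH$. Weights are normalized by $\exp(i\zeta)^*s=e^{\langle\alpha,\zeta\rangle}s$. Thus for $s\in R_{k,\alpha}$ and $\zeta\in\mathrm{Lie}(T)$,
\begin{equation}\label{weight}
\frac{d}{dt}\Big|_{t=0}\ \frac1k\log\big(|s|^2e^{-kv}\big)(\exp(it\zeta)x)=2\langle\alpha/k-m_v^T(x),\zeta\rangle.
\end{equation}

Let $\MA_g(v)$ be the probability measure proportional to $g(m^T_v)\omega_v^n$, and let $E$ be its primitive with $E(0)=0$. The functional $E$ is increasing and satisfies $E(v+c)=E(v)+c$. It extends to an upper semicontinuous functional on $\PSH$, continuous along decreasing sequences. It is finite precisely on the space $\mathcal{E}^1$ of invariant potentials of finite energy, to which $\MA_g$ also extends. This space carries Darvas' metric $d_1$, for which weak geodesics are geodesics and $G$ acts by isometries \cite{Da}. One has $|\sup v|\leq C(1+d_1(v,0))$. Since $g$ is bounded above and below, $E(v)-E(u)$ is comparable to $d_1(u,v)$ when $u\leq v$.

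\begin{definition}
Put $\mu_v=e^{-v}\nu/\int e^{-v}d\nu$. A potential $v\in\mathcal{E}^1$ is a $g$-soliton if $\MA_g(v)=\mu_v$. The Ding functional is $\Ding(v)=-E(v)-\log\int e^{-v}d\nu$.
\end{definition}

\begin{Theorem}[\cite{Bern,BBEGZ,BWN,HL}]\label{known}
Along weak geodesics $E$ is affine and $\Ding$ is convex. The $g$-solitons are exactly the minimizers of $\Ding$ on $\mathcal{E}^1$, and they are bounded. If one exists, then $E$ and $\Ding$ are $G$-invariant, the $g$-solitons form a single $G$-orbit up to additive constants, and $G$ is the complexification of the compact stabilizer of any one of them.
\end{Theorem}

Write $\Ent(\mu|\nu')$ for relative entropy, and $\Ent(\mu)=\Ent(\mu|\nu)\geq0$. Recall that
\begin{equation}\label{legendre}
\Ent(\mu|\nu')=\sup_f\Big(\int f\,d\mu-\log\int e^f\,d\nu'\Big),
\end{equation}
where $f$ may range over either continuous or bounded Borel functions. Skoda's uniform integrability theorem and~(\ref{legendre}) give a constant $C_0$ such that
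\begin{equation}\label{skoda}
-\int v\,d\mu\leq C_0(1+\Ent(\mu))\qquad\text{for }\mu\in\cP,\ v\in\cB,\ \sup v\geq0.
\end{equation}
We also use the Moser-Trudinger inequality without sharp constant \cite{BB,DGL}, applied on $\tilde X$ together with H\"older's inequality: for every $q>0$,
\begin{equation}\label{MT}
\log\int e^{-qv}d\nu\leq C_q(1+|E(v)|)\qquad\text{for }v\in\mathcal{E}^1,\ \sup v=0.
\end{equation}
In particular, if $v_j\to v$ in $L^1$ with $\sup v_j$ and $E(v_j)$ bounded, then $e^{-v_j}\to e^{-v}$ in $L^1(\nu)$.

The pluricomplex energy and the free energy of a measure are
\begin{equation}\label{F}
E^*(\mu)=\sup_{v\in\cB}\Big(E(v)-\int v\,d\mu\Big),\qquad F(\mu)=\Ent(\mu)-E^*(\mu),
\end{equation}
with $F=+\infty$ where the entropy is infinite. The supremum may equally be taken over $\cH$, and $0\leq E^*\leq C_0(1+\Ent)$. It will be convenient to write $F(\mu)=\inf_{v\in\cB}\cG(\mu,v)$, where
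\begin{equation}\label{G}
\cG(\mu,v)=\Ent(\mu)+\int v\,d\mu-E(v)=\Ent(\mu|\mu_v)+\Ding(v).
\end{equation}

The next proposition is an instance of the properness principle of Darvas and Rubinstein \cite{DR}; for constant $g$ it is in \cite{Da}. We recall the argument, since we need it for general $g$ and for potentials which are only $T$-invariant.

\begin{prop}\label{proper}
Suppose a $g$-soliton exists. For every $v\in\cB$ there is $\sigma\in G$ such that
\begin{equation*}
\sup(\sigma\cdot v)-E(\sigma\cdot v)\leq C\big(1+\Ding(v)-\min\Ding\big).
\end{equation*}
\end{prop}

\begin{proof}
Normalize all potentials by $E=0$, and let $v_0$ be a soliton. It suffices to bound $d_1(v,G\cdot v_0)$ by the right hand side. If this fails, there are $v_j$ with $t_j=d_1(v_j,G\cdot v_0)\to\infty$ and $\Ding(v_j)-\min\Ding=o(t_j)$. Acting by $G$, we may assume $d_1(v_j,v_0)\leq t_j+1$. Let $w_j$ be the point at distance $2$ from $v_0$ on the weak geodesic to $v_j$. Then $E(w_j)=0$, $d_1(w_j,G\cdot v_0)\geq1$, and $\Ding(w_j)\to\min\Ding$ by convexity. A subsequence converges in $L^1$ to some $w$ with $E(w)\geq0$, and $\Ding(w)=\min\Ding-E(w)$. Hence $E(w)=0$ and $w\in G\cdot v_0$. The functions $\tilde w_j=(\sup_{i\geq j}w_i)^*$ decrease to $w$, so
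\begin{equation*}
d_1(w_j,w)\leq d_1(w_j,\tilde w_j)+d_1(\tilde w_j,w)\leq CE(\tilde w_j)\to0,
\end{equation*}
a contradiction.
\end{proof}

\section{A Countable Family of Potentials}

The following proposition says that, up to a small error, there are only exponentially many potentials of a given energy. The proof uses Demailly's approximation \cite{De} at one fixed level. The use of H\"older's inequality to compare a potential with its approximation goes back to Demailly and Koll\'ar \cite{DK}, and is central to Zhang's work \cite{Zh}.

\begin{prop}\label{net}
Given $q\geq1$ and $\epsilon>0$, there are a countable set $\cF\subset\cB$ and a constant $C$ with the following properties.
\begin{enumerate}
\item For every $u\in\cB$ with $\sup u=0$ there is $v\in\cF$ with $u\leq v$ and $\|e^{v-u}\|_{L^q(\nu)}\leq e^\epsilon$.
\item Every $v\in\cF$ satisfies $0\leq\sup v\leq C$ and $\|v\|_\infty\leq C(1+|E(v)|)$.
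\item $\sum_{v\in\cF}e^{-C|E(v)|}<\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $Q\geq2q$ with $2^{1/Q}\leq e^{\epsilon/2}$. Given $u$, let $t\geq0$ be an integer maximizing $e^{2Qt}\nu(u\leq-t)$, and put $u'=\max(u,-t-1)$. By maximality,
\begin{equation}\label{trunc}
\nu(u\leq-t)\geq e^{-2Qt},\qquad\nu(u\leq-t-j)\leq e^{-2Qj}\quad(j\geq1).
\end{equation}
The second inequality gives $\int e^{Q(u'-u)}d\nu\leq1+\sum_{j\geq1}e^{-Qj}\leq2$, so $\|e^{u'-u}\|_{L^Q(\nu)}\leq e^{\epsilon/2}$.

We now work on $\tilde X$. Fix a sufficiently ample line bundle $A$ with a smooth metric. For $l$ divisible by $k_0$ and a Hermitian inner product $M$ on $H^0(\tilde X,lL+A)$, set $B_M=\sum|s_i|^2$, where $(s_i)$ is $M$-orthonormal. Let $d_l=O(l^n)$ be the dimension of this space. Let $M$ be the inner product $\int|s|^2e^{-lu'}dV$, and let $I$ be the inner product $\int|s|^2dV$. The Ohsawa-Takegoshi theorem provides a constant $C_1$, independent of $l$ and $u'$, with $e^{lu'}\leq C_1B_M$; see \cite{De}. Clearly $\int B_Me^{-lu'}dV=d_l$.

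We have $I\leq M\leq e^{l(t+1)}I$. In a fixed $I$-orthonormal basis, round the real and imaginary parts of the entries of $\frac34M$ to multiples of $1/(8d_l)$. This gives an inner product $M'$ with $\frac12M\leq M'\leq M$. For fixed $l$ and $t$, at most $e^{C_l(1+t)}$ different $M'$ arise. The continuous function $w=l^{-1}\log(C_1B_{M'})$ satisfies
\begin{equation*}
u'\leq w\leq C_l,\qquad\int e^{l(w-u')}dV\leq2C_1d_l.
\end{equation*}
If $p'$ is the exponent conjugate to $p$, H\"older's inequality yields
\begin{equation*}
\|e^{w-u'}\|_{L^{l/p'}(\nu)}\leq\big(2C_1d_l\|f_\nu\|_{L^p}^{p'}\big)^{1/l}.
\end{equation*}
We fix $l$ so large that $l/p'\geq6Q$ and the right hand side is at most $e^{\epsilon/2}$.

Let $v$ be the regularized supremum of all functions in $\PSH$ whose pullbacks are at most $w$. Then $v\in\cB$ depends only on $M'$, and $u'\leq v\leq w$. Let $\cF_t$ be the set of all $v$ obtained in this way with a given $t$, and let $\cF=\bigcup_t\cF_t$. Property (1) follows by writing $e^{v-u}=e^{v-u'}e^{u'-u}$.

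By the first inequality in~(\ref{trunc}) and Cauchy-Schwarz,
\begin{equation*}
e^{Qt}\leq\int e^{-3Qu'}d\nu\leq C\Big(\int e^{-6Qv}d\nu\Big)^{1/2}.
\end{equation*}
Since $0\leq\sup v\leq C$, inequality~(\ref{MT}) shows that $t\leq C(1+|E(v)|)$ for $v\in\cF_t$. As $v\geq-t-1$ and $\#\cF_t\leq e^{C(1+t)}$, properties (2) and (3) follow.
\end{proof}

As a first application we recover a continuity property which, for constant $g$, is proved in \cite{BBEGZ}.

\begin{Lemma}\label{usc}
If $\mu_j\to\mu$ in $\cP$ and $\Ent(\mu_j)\leq B$, then $\limsup E^*(\mu_j)\leq E^*(\mu)$.
\end{Lemma}

\begin{proof}
We may assume that $E^*(\mu_j)$ converges. Choose $u_j\in\cB$ with $\sup u_j=0$ and $E(u_j)-\int u_j\,d\mu_j\geq E^*(\mu_j)-1/j$. By~(\ref{skoda}), $E(u_j)$ is bounded. The corresponding elements of $\cF$ then have bounded energy, so by Proposition~\ref{net}(3) they are all equal to one function $v$ along a subsequence. By~(\ref{legendre}), $\int(v-u_j)\,d\mu_j\leq B/q+\epsilon$. Hence
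\begin{equation*}
E^*(\mu_j)\leq E(v)-\int v\,d\mu_j+B/q+\epsilon+1/j.
\end{equation*}
The densities of the $\mu_j$ are uniformly integrable and $v$ is bounded, so $\int v\,d\mu_j\to\int v\,d\mu$. Thus $\lim E^*(\mu_j)\leq E^*(\mu)+B/q+\epsilon$, and $q,\epsilon$ are arbitrary.
\end{proof}

\section{The Mixed Discriminant}

Let $\cV=\bigoplus_bV_b$, a space of dimension $N$. All Hermitian forms on $\cV$ below are block diagonal. Let $H_\nu$ be the form given on each block by the $L^2(\nu)$ norm. For $v\in\cB$, John's theorem gives a form $H_v$ such that
\begin{equation}\label{john}
H_v(s)\leq\|s\|_v^2\leq2N\,H_v(s)\qquad\text{for }s\in V_b.
\end{equation}
Define the quantized energy by
\begin{equation*}
E_k(v)=-\frac1{kN}\log\frac{\det H_v}{\det H_\nu}.
\end{equation*}
The following lemma is due to Berman and Witt Nystr\"om \cite{BWN}. We indicate how it follows from the unweighted case.

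\begin{Lemma}\label{quant}
For $v\in\cH$ we have $E_k(v)\to E(v)$.
\end{Lemma}

\begin{proof}
By~(\ref{BM}) we may replace $H_v$ by $\int|s|^2e^{-kv}d\nu$. Then
\begin{equation*}
\frac{d}{dt}E_k(tv)=\int v\,\frac1N\sum_\alpha n_\alpha B_\alpha\,d\nu,
\end{equation*}
where $B_\alpha=\sum|s_i|^2e^{-ktv}$ for a basis of $R_{k,\alpha}$ orthonormal for the weight $tv$. By \cite[Theorem B]{BBW}, the measure $\sum_\alpha B_\alpha\nu$ converges to $\omega_{tv}^n$ when both are normalized to have mass one. At a point where $|m^T_{tv}-\alpha/k|\geq\delta$, formula~(\ref{weight}) shows that a short displacement along the complexified torus multiplies $B_\alpha$ by at least $e^{c(\delta)k}$. Since $B_\alpha\leq e^{o(k)}$ everywhere, $B_\alpha$ is exponentially small at such points. So the probability measure $N^{-1}\sum n_\alpha B_\alpha\nu$ converges to $\MA_g(tv)$. Integrating in $t$ gives the lemma.
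\end{proof}

We need one half of this convergence uniformly in $v$. For this we use Witt Nystr\"om's Chebyshev transform \cite{WN}.

\begin{prop}\label{uniform}
There are $\epsilon_k\to0$ such that $E_k(v)\leq E(v)+\epsilon_k(1+\|v\|_\infty)$ for all $v\in\cB$.
\end{prop}

\begin{proof}
Choose an irreducible subvariety $X'\subset X$ of dimension $n-\dim T$ which is smooth and transversal to the orbit of the complexified torus at a general point. No nonzero weight vector vanishes on $X'$. Fix algebraic local coordinates on $X'$ at this point, and a local frame of $k_0L$. For $0\neq s\in R_{k,\alpha}$, let $e(s)$ be the lexicographically least exponent in the Taylor series of $s|_{X'}$, and put $\beta(s)=(\alpha,e(s))\in\mathbb{Z}^n$. Call $s$ monic if the corresponding coefficient is $1$.

The pairs $(k,\beta(s))$ form a semigroup with $|\beta|\leq Ck$, and $R_{k,\alpha}$ contributes exactly $\dim R_{k,\alpha}$ of them. Since $\dim R_k$ grows like $k^n$, the points $\beta/k$ equidistribute in a convex body $\mathcal{O}\subset\mathbb{R}^n$ \cite{LM,KK}. Therefore the probability measures $\lambda_k=N^{-1}\sum_\beta n_\alpha\delta_{\beta/k}$ converge to an absolutely continuous measure $\lambda$ on $\mathcal{O}$. Set
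\begin{equation*}
c_{v,k}(\beta/k)=\frac1k\inf\big\{\log\|s\|_v^2:s\in R_{k,\alpha}\text{ monic},\ \beta(s)=\beta\big\}.
\end{equation*}
Then $|c_{v,k}-c_{0,k}|\leq\|v\|_\infty$. The Gram determinant of a monic basis with distinct exponents is the product of the squared distances from each element to the span of those with larger exponent. Hence~(\ref{BM}) and~(\ref{john}) give, uniformly in $v$,
\begin{equation}\label{cheb}
E_k(v)=\int(c_{0,k}-c_{v,k})\,d\lambda_k+o(1).
\end{equation}

The function $kc_{v,k}(\beta/k)$ is subadditive on the semigroup, and Cauchy's estimates bound it below by a multiple of $k$. By \cite[Theorem 3.1]{WN}, these two properties imply that $c_{v,k}$ converges, locally uniformly in the interior of $\mathcal{O}$, to a finite convex function $c_v$. Taking powers of sections shows that $c_{v,k}\geq c_v$ there. By~(\ref{cheb}), $E_k(v)$ converges to $E_\infty(v)=\int(c_0-c_v)\,d\lambda$. The functional $E_\infty$ is increasing and equals $E$ on $\cH$ by Lemma~\ref{quant}. Approximating from above, we get $E_\infty\leq E$ on $\cB$.

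Given $\epsilon>0$, let $0\leq\psi\leq1$ be continuous, with compact support in the interior of $\mathcal{O}$ and $\int(1-\psi)\,d\lambda\leq\epsilon$. Using $c_{v,k}\geq c_v$ and the convergence of $c_{0,k}$, we obtain
\begin{equation*}
E_k(v)\leq\int\psi\,(c_0-c_v)\,d\lambda_k+(\epsilon+o(1))(1+\|v\|_\infty),
\end{equation*}
uniformly in $v$. The functions $c_v/(1+\|v\|_\infty)$ are convex and locally uniformly bounded, so they are equicontinuous on the support of $\psi$. We may therefore replace $\lambda_k$ by $\lambda$ with a uniform error $o(1)(1+\|v\|_\infty)$. Thus $E_k(v)\leq E_\infty(v)+(2\epsilon+o(1))(1+\|v\|_\infty)$, and the proposition follows.
\end{proof}

We turn to the factorization of $D$. For Hermitian forms $H>0$ and $A_1,\dots,A_j$ on $\cV$, with $0\leq j\leq N$, define
\begin{equation*}
W_H(A_1,\dots,A_j)=\frac{\partial^j}{\partial z_1\cdots\partial z_j}\Big|_{z=0}\frac{\det(H+z_1A_1+\dots+z_jA_j)}{\det H}.
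\end{equation*}
This is a mixed discriminant. It is symmetric and multilinear, nonnegative on semipositive forms, and positive on positive forms. For $y\in X$ let $A(y)$ be the form $(s_b)\mapsto\sum_b|s_b(y)|^2$. The Cauchy-Binet formula, applied in each block, shows that for every $H$
\begin{equation}\label{DW}
D(x)=\frac{\det H}{\det H_\nu}\,W_H\big(A(x_1),\dots,A(x_N)\big).
\end{equation}
The next lemma is the Rayleigh inequality for real stable polynomials \cite{BoB,Br}.

\begin{Lemma}\label{rayleigh}
Let $\mathbf{A}=(A_1,\dots,A_j)$ with $j\leq N-2$, and let all forms be positive. Then
\begin{equation*}
W_H(\mathbf{A},A',A'')\,W_H(\mathbf{A})\leq W_H(\mathbf{A},A')\,W_H(\mathbf{A},A'').
\end{equation*}
\end{Lemma}

\begin{proof}
The polynomial $\det(H+\sum z_iA_i+z'A'+z''A'')$ has no zero when all variables lie in the upper half plane, because the matrix then has positive imaginary part. By the theorems of Gauss-Lucas and Hurwitz, the same is true of its derivative $P$ in $z_1,\dots,z_j$, which has real coefficients and satisfies $P(0)>0$. Factoring $P$ in the variable $z'$ gives $\mathrm{Im}(\partial_{z'}P/P)\leq0$ on this domain. By continuity this persists when $z''=it$ for small $t>0$ and the other variables vanish. Hence $\partial_{z''}(\partial_{z'}P/P)(0)\leq0$, which is the assertion.
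\end{proof}

To avoid the zeros of $D$ we regularize. For $\tau>0$ put $A_\tau(y)=A(y)+\tau H_\nu$, and define $D_\tau$ by~(\ref{DW}) with $A_\tau$ in place of $A$. Then $D_\tau$ decreases to $D$ as $\tau\to0$. Given $v\in\cB$ and $x\in X^N$, define for $1\leq j\leq N$
\begin{equation*}
\phi^v_j(y)=\frac1k\log\frac{W_{H_v}\big(A_\tau(x_1),\dots,A_\tau(x_{j-1}),A_\tau(y)\big)}{W_{H_v}\big(A_\tau(x_1),\dots,A_\tau(x_{j-1})\big)}.
\end{equation*}
The function $\phi_j^v$ depends on $x$ only through $x_1,\dots,x_{j-1}$, and
\begin{equation}\label{chain}
D_\tau(x)^{-1/k}=e^{NE_k(v)}\prod_{j=1}^Ne^{-\phi_j^v(x_j)}.
\end{equation}
Let $u_{x,\tau}$ be the function $k^{-1}\log D_\tau(x_1,\dots,x_{N-1},\cdot)$ minus its supremum.

\begin{prop}\label{barrier}
We have $u_{x,\tau}\in\cB$ and $\phi_1^v\geq\dots\geq\phi^v_N$. If $u_{x,\tau}\leq v$, then
\begin{equation*}
\phi_j^v\geq u_{x,\tau}-\frac{\log N}{k}\qquad\text{for all }j.
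\end{equation*}
\end{prop}

\begin{proof}
The monotonicity is Lemma~\ref{rayleigh}. Put $\mathbf{A}=(A_\tau(x_1),\dots,A_\tau(x_{N-1}))$. The linear functional $A'\mapsto W_{H_v}(\mathbf{A},A')/W_{H_v}(\mathbf{A})$ on block diagonal forms is positive. Hence it equals $\sum_{i=1}^NA'(t_i)$ for certain vectors $t_i$, each lying in one block. Consequently
\begin{equation*}
e^{k\phi_N^v}=\sum_i|t_i|^2+\tau\sum_iH_\nu(t_i),
\end{equation*}
so $\phi_N^v\in\cB$. By~(\ref{DW}), $\phi_N^v=u_{x,\tau}+c$ for a real constant $c$. The coefficient of $z_1\cdots z_{N-1}$ in $\det((1+z)H_v+\sum z_jA_j)$ is proportional to $1+z$, by homogeneity. So our functional takes the value $1$ at $H_v$. If $u_{x,\tau}\leq v$ then $\|t_i\|_v^2\leq e^{kc}$, and~(\ref{john}) gives
\begin{equation*}
1=\sum_iH_v(t_i)\leq Ne^{kc}.
\end{equation*}
This proves the inequality for $j=N$, and hence for all $j$.
\end{proof}

The monotonicity also gives the usual upper bound for $D$. Indeed, as $\tau\to0$ the function $e^{k\phi_1^v}$ tends to $\mathrm{tr}_{H_v}A\leq2N^2e^{kv}$. By~(\ref{chain}) and Lemma~\ref{quant}, for each $v\in\cH$ we have, uniformly in $x$,
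\begin{equation}\label{easy}
-\frac1{kN}\log D(x)\geq E(v)-\int v\,d\delta_N(x)-o(1).
\end{equation}

\section{Proof of Theorem~\ref{main}}

\subsection{Upper Bound for the Partition Function}
The main estimate does not require the existence of a soliton. Note that for $\cU=\PSH/\mathbb{R}$ its hypothesis simply says that $\Ent\geq\gamma'(E^*+a)$ on $\cC$.

\begin{prop}\label{upper}
Let $\cC\subset\cP$ be closed and convex, let $\cU\subset\PSH/\mathbb{R}$ be closed, and let $1\leq\gamma<\gamma'$, $\eta>0$ and $a\in\mathbb{R}$. Suppose that
\begin{equation}\label{hyp}
\frac1{\gamma'}\Ent(\mu)+\int v\,d\mu-E(v)\geq a
\end{equation}
for all $\mu\in\cC$ and all $v\in\cB$ with $\dist(v,\cU)\leq\eta$. Then
\begin{equation*}
\limsup_{k\to\infty}\frac1N\log\int_{\{\delta_N\in\cC,\ u_x\in\cU\}}D^{-\gamma/k}\,d\nu^{\otimes N}\leq-\gamma a.
\end{equation*}
\end{prop}

\begin{proof}
We may assume $\cC\neq\emptyset$. Where $D(x)>0$ we have $\dist(u_{x,\tau},u_x)\to0$ as $\tau\to0$. By Fatou's lemma it suffices to bound, uniformly in $\tau$, the integral of $D_\tau^{-\gamma/k}$ over
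\begin{equation*}
\Omega=\{x:\delta_N(x)\in\cC,\ \dist(u_{x,\tau},\cU)\leq\eta/2\}.
\end{equation*}
Fix $p>1$ with $p\gamma<\gamma'$, put $q=p\gamma/(p-1)$, and fix $0<\epsilon<\eta/4$. Let $\cF$ be given by Proposition~\ref{net}, and let $\cF'$ consist of the $v\in\cF$ with $\dist(v,\cU)\leq\eta$. For $v\in\cF'$, let $\Omega_v$ be the set of $x$ such that $\delta_N(x)\in\cC$ and
\begin{equation}\label{predict}
\|e^{v-\phi_j^v}\|_{L^q(\nu)}\leq e^\epsilon N^{1/k}\qquad\text{for }j=1,\dots,N.
\end{equation}
These sets cover $\Omega$. Indeed, given $x\in\Omega$, take the $v\in\cF$ associated with $u_{x,\tau}$. Jensen's inequality gives $\dist(v,u_{x,\tau})\leq2\epsilon$, so $v\in\cF'$, and~(\ref{predict}) follows from Proposition~\ref{barrier}.

Fix $\theta<1$ so close to $1$ that $1/(p\gamma)\geq\theta/\gamma'+(1-\theta)C_0$. For $v\in\cF'$ and $\mu\in\cC$, inequalities~(\ref{hyp}) and~(\ref{skoda}) give
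\begin{equation*}
\frac1{p\gamma}\Ent(\mu\,|\,e^{-p\gamma v}\nu)=\frac1{p\gamma}\Ent(\mu)+\int v\,d\mu\geq a_v:=\theta(E(v)+a)-(1-\theta)C_0.
\end{equation*}
Since $\cC$ is compact and convex, the minimax theorem applies to~(\ref{legendre}). It yields a continuous function $f$, depending on $v$, such that
\begin{equation*}
\int f\,d\mu\geq0\ \text{ for all }\mu\in\cC,\qquad\log\int e^{f-p\gamma v}d\nu\leq p\gamma(\epsilon-a_v).
\end{equation*}
Whenever the $j$-th inequality in~(\ref{predict}) holds, H\"older's inequality gives
\begin{equation}\label{onestep}
\int e^{f/p-\gamma\phi_j^v}d\nu\leq\Big(\int e^{f-p\gamma v}d\nu\Big)^{1/p}\|e^{v-\phi_j^v}\|_{L^q(\nu)}^\gamma\leq\big(e^{2\epsilon-a_v}N^{1/k}\big)^\gamma.
\end{equation}

Let $\mathbf{1}_j(x_1,\dots,x_{j-1})$ be the indicator function of the $j$-th condition in~(\ref{predict}). On $\Omega_v$ we have $\sum_jf(x_j)\geq0$, so~(\ref{chain}) implies
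\begin{equation*}
\int_{\Omega_v}D_\tau^{-\gamma/k}d\nu^{\otimes N}\leq e^{\gamma NE_k(v)}\int_{X^N}\prod_{j=1}^N\mathbf{1}_j\,e^{f(x_j)/p-\gamma\phi_j^v(x_j)}\,d\nu^{\otimes N}.
\end{equation*}
Both $\mathbf{1}_j$ and $\phi_j^v$ depend only on the points before $x_j$. We may therefore integrate successively in $x_N,x_{N-1},\dots,x_1$, applying~(\ref{onestep}) each time. This gives
\begin{equation*}
\frac1{\gamma N}\log\int_{\Omega_v}D_\tau^{-\gamma/k}d\nu^{\otimes N}\leq E_k(v)-a_v+2\epsilon+\frac{\log N}k.
\end{equation*}
By Propositions~\ref{uniform} and~\ref{net}(2), we have $E_k(v)\leq E(v)+C\epsilon_k(1+|E(v)|)$ and $E(v)\leq C-|E(v)|$. So for $k$ large, independently of $v$ and $\tau$, the right hand side is at most
\begin{equation*}
-\theta a+3\epsilon+(1-\theta)C-\tfrac12(1-\theta)|E(v)|,
\end{equation*}
where $C$ does not depend on $\theta$. Since $N\to\infty$, Proposition~\ref{net}(3) shows that the sums $\sum_{v\in\cF}e^{-\gamma N(1-\theta)|E(v)|/2}$ are bounded for large $k$. Hence the limit superior in the statement is at most $\gamma(-\theta a+3\epsilon+(1-\theta)C)$. Let $\theta\to1$, and then $\epsilon\to0$.
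\end{proof}

\subsection{The Free Energy Near the Zero Level}
From now on we assume that a $g$-soliton exists. By~(\ref{G}) we have $F\geq\min\Ding$, with equality at the measure $\mu_v$ of every soliton $v$.

\begin{Lemma}\label{minseq}
Suppose $\mu_j\to\mu$ with bounded entropy, and $v_j\in\cB$ satisfy $\sup v_j=0$ and $\cG(\mu_j,v_j)\to\min\Ding$. Then a subsequence of $v_j$ converges in $L^1$ to a soliton $v$, and $\mu=\mu_v$. In particular, the minimizers of $F$ are exactly the soliton measures.
\end{Lemma}

\begin{proof}
By~(\ref{skoda}) and the first expression in~(\ref{G}), $E(v_j)$ is bounded. By the second, $\Ding(v_j)\to\min\Ding$ and $\Ent(\mu_j|\mu_{v_j})\to0$. If $v$ is an $L^1$ limit of a subsequence, then $\mu_{v_j}\to\mu_v$ and $\Ding(v)\leq\min\Ding$. Pinsker's inequality gives $\mu=\mu_v$.
\end{proof}

We recall some standard properties of the moment map. Each $\sigma\in G$ is uniquely of the form $\kappa\exp(i\zeta)$ with $\kappa\in K$ and $\zeta\in\fk$, and then $u_\sigma=u_{\exp(i\zeta)}$. For $\mu\in\cP$, let $\Theta_\mu$ be the Hermitian form $\int|\zeta|_\omega^2\,d\mu$ on $\mathrm{Lie}(G)$. It is positive definite when $\mu$ is absolutely continuous. We normalize it by a universal constant so that, for $\sigma_t=\exp(it\zeta)$,
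\begin{equation}\label{KN}
\frac{d}{dt}\int u_{\sigma_t}d\mu=2\langle m((\sigma_t)_*\mu),\zeta\rangle,\qquad\frac{d^2}{dt^2}\int u_{\sigma_t}d\mu=2\Theta_{(\sigma_t)_*\mu}(\zeta).
\end{equation}
In particular $u_{\exp(i\zeta)}\geq2\langle m,\zeta\rangle$. The critical points of $\sigma\mapsto\int u_\sigma d\mu$ on $K\backslash G$ are the points where $m(\sigma_*\mu)=0$. Differentiating $\int e^{-u_\sigma}d\nu=1$ gives $m(\nu)=0$. As $\langle m,\zeta\rangle$ is nonconstant for $\zeta\neq0$, it follows that $\max_X\langle m,\zeta\rangle\geq c|\zeta|$. For K\"ahler-Einstein metrics on log Fano manifolds the next lemma is in \cite{ABS}, as is the observation that vanishing moment selects the best representative of an orbit.

\begin{Lemma}\label{unique}
Exactly one soliton measure $\mu_*$ lies in $\cP_0$.
\end{Lemma}

\begin{proof}
Let $\mu$ be a soliton measure. By~(\ref{skoda}), $\int u_{\exp(i\zeta)}d\mu\geq\sup u_{\exp(i\zeta)}-C\geq c|\zeta|-C$. So there is a critical point, and hence a soliton measure $\mu_*\in\cP_0$. Suppose also $\sigma_*\mu_*\in\cP_0$, with $\sigma=\kappa\exp(i\zeta)$. The first derivative in~(\ref{KN}), for the measure $\mu_*$, then vanishes at $t=0$ and $t=1$. By strict convexity $\zeta=0$, so $\sigma\in K$. In particular the stabilizer of $\mu_*$ is contained in $K$. It is a maximal compact subgroup by Theorem~\ref{known}, so it equals $K$. Thus $\sigma_*\mu_*=\mu_*$.
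\end{proof}

\begin{prop}\label{coercive}
There are $\epsilon_0>0$ and $C$ such that $E^*(\mu)\leq(1-\epsilon_0)\Ent(\mu)+C$ whenever $|m(\mu)|\leq\epsilon_0$.
\end{prop}

\begin{proof}
We may assume $\Ent(\mu)<\infty$. Suppose first that $m(\mu)=0$, and put $t=1+F(\mu)-\min\Ding\geq1$. Choose $v\in\cB$ with $\cG(\mu,v)\leq F(\mu)+1$, so that $\Ding(v)-\min\Ding\leq t$. Take $\sigma$ from Proposition~\ref{proper}, and set $v'=\sigma\cdot v-\sup(\sigma\cdot v)$ and $\mu'=(\sigma^{-1})_*\mu$. Then $|E(v')|\leq Ct$ and $\cG(\mu',v')=\cG(\mu,v)\leq Ct$. By~(\ref{legendre}) and~(\ref{MT}) with $q=2$,
\begin{equation*}
\Ent(\mu')\leq Ct-\int v'd\mu'\leq Ct+\tfrac12\Ent(\mu').
\end{equation*}
On the other hand $\Ent(\mu')=\Ent(\mu)+\int u_{\sigma^{-1}}d\mu$, and the last integral is nonnegative because $m(\mu)=0$. Therefore $\Ent(\mu)\leq Ct$. This means that $E^*\leq(1-c)\Ent+C$ on $\cP_0$, for some $0<c<1$.

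Now let $0<\delta<1$. The moments of the probability measures $(1+\langle m,\zeta\rangle)\nu$ with $\sup|\langle m,\zeta\rangle|\leq1$ fill a neighbourhood of $0$. So if $|m(\mu)|$ is small in terms of $\delta$, there is such a measure $\mu_1$ with $\tilde\mu=(1-\delta)\mu+\delta\mu_1\in\cP_0$. We have $\Ent(\tilde\mu)\leq\Ent(\mu)+\log2$. For $\sup v=0$ we have $-\int v\,d\mu\leq-\int v\,d\tilde\mu-\delta\int v\,d\mu$, and~(\ref{skoda}) gives
\begin{equation*}
E^*(\mu)\leq E^*(\tilde\mu)+\delta C_0(1+\Ent(\mu))\leq(1-c+\delta C_0)\Ent(\mu)+C.
\end{equation*}
It remains to take $\delta C_0\leq c/2$.
\end{proof}

We can now verify the hypothesis of Proposition~\ref{upper}.

\begin{Lemma}\label{local}
\begin{enumerate}
\item Let $\mu\in\cP_0$ and $a<F(\mu)$. There are $\gamma'>1$ and a closed convex neighbourhood $\cC$ of $\mu$ in $\cP$ on which $\Ent\geq\gamma'(E^*+a)$. In particular $F$ is lower semicontinuous on $\cP_0$.
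\item Let $\eta>0$. There are $\gamma'>1$, $a>F(\mu_*)$ and a closed convex neighbourhood $\cC$ of $\mu_*$ in $\cP$ such that~(\ref{hyp}) holds for all $\mu\in\cC$ and $v\in\cB$ with $\dist(v,v_*)\geq\eta$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If (1) fails, there are $\mu_j\to\mu$ and $\gamma_j\to1$ with $\Ent(\mu_j)<\gamma_j(E^*(\mu_j)+a)$. The entropies are bounded, by Proposition~\ref{coercive}. Lemma~\ref{usc} and the lower semicontinuity of entropy then give $F(\mu)\leq a$, a contradiction.

If (2) fails, there are $\mu_j\to\mu_*$, $\gamma_j\to1$ and $v_j$ with $\sup v_j=0$, $\dist(v_j,v_*)\geq\eta$ and
\begin{equation*}
\gamma_j^{-1}\Ent(\mu_j)+\int v_j\,d\mu_j-E(v_j)<\min\Ding+1/j.
\end{equation*}
Again the entropies are bounded, so $\cG(\mu_j,v_j)\to\min\Ding$. By Lemma~\ref{minseq}, a subsequence of $v_j$ converges to $v_*$ up to a constant. This is a contradiction.
\end{proof}

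\subsection{Conditioning on the Moment Map}
The group $G$ preserves each $R_{k,\alpha}$, and so acts on $\cV$. From~(\ref{D}),
\begin{equation*}
D(\sigma x)=|\det(\sigma^*|_{\cV})|^2\,e^{-k\sum_ju_\sigma(x_j)}D(x).
\end{equation*}
It follows that $\sigma^*\nu^{(k)}=\chi_k(\sigma)\nu^{(k)}$ for a positive character $\chi_k$. The weights of $i\zeta$ on $R_k$ are $O(k|\zeta|)$, so $|\log\chi_k(\exp i\zeta)|\leq CN|\zeta|$. It also follows that $z(x)=(\delta_N(x),u_x)$ is an equivariant map from $\{D>0\}$ to the compact space $\cP\times(\PSH/\mathbb{R})$, on which $G$ acts continuously.

\begin{prop}\label{reduce}
\begin{enumerate}
\item Let $\mathcal{W}\subset\cP\times(\PSH/\mathbb{R})$ be closed, let $\mathcal{W}'$ be a closed neighbourhood of it, and let $\gamma>1$. Then
\begin{equation*}
\limsup\frac1N\log\nu_0^{(k)}(z\in\mathcal{W})\leq\limsup\frac1{\gamma N}\log\int_{\{z\in\mathcal{W}'\}}D^{-\gamma/k}d\nu^{\otimes N}.
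\end{equation*}
\item Let $U\subset\cP$ be an open neighbourhood of $\mu\in\cP_0$. Then
\begin{equation*}
\liminf\frac1N\log\nu_0^{(k)}(\delta_N\in U)\geq-F(\mu).
\end{equation*}
\end{enumerate}
\end{prop}

\begin{proof}
We first observe that (2) holds for $\nu^{(k)}$. Indeed, for $v\in\cH$ and $\epsilon>0$ we may shrink $U$ so that $\int v\,d\mu'\leq\int v\,d\mu+\epsilon$ on $U$. Then~(\ref{easy}) and Sanov's theorem bound the limit inferior from below by $-\cG(\mu,v)-\epsilon$. When $G$ is trivial this proves (2), and (1) is H\"older's inequality. So we assume $d=\dim\fk>0$.

Let $X^\circ$ be the smooth locus of $X\setminus\mathrm{supp}\,\Delta$. The measure $\nu_0^{(k)}$ lives on the $K$-invariant manifold
\begin{equation*}
\Sigma=\{x\in(X^\circ)^N:D(x)>0,\ m(\delta_N(x))=0,\ Q_x>0\},
\end{equation*}
where $Q_x$ is the real part of $\Theta_{\delta_N(x)}$ restricted to $\fk$. (Removing $\{D=0\}$ is harmless, since this set is $G$-invariant and null.) The derivative of $m(\delta_N)$ along $i\fk$ is $Q_x$. So the contraction of $\nu^{(k)}$ with an orthonormal basis of $i\fk$ is the measure $\hat\nu=(\det Q_x)\,\nu_0^{(k)}$ on $\Sigma$.

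Consider $\Psi:\fk\times\Sigma\to X^N$, given by $\Psi(\zeta,x)=\exp(i\zeta)x$. If $x$ and $\sigma x$ both lie in $\Sigma$, the convexity argument of Lemma~\ref{unique} shows that $\sigma\in K$. Hence $\Psi$ is injective. Since the orbits of $K$ are tangent to $\Sigma$,
\begin{equation*}
\Psi^*\nu^{(k)}=\chi_k(\exp i\zeta)\,j(\zeta)\,d\zeta\otimes\hat\nu,
\end{equation*}
where $j>0$ is the Jacobian of the exponential map of $G/K$. Let $B_\rho\subset\fk$ be the ball of radius $\rho\leq1$. For Borel sets $\Sigma'\subset\Sigma$ we obtain, with $c_\rho>0$ independent of $k$,
\begin{equation}\label{tube}
c_\rho e^{-C\rho N}\hat\nu(\Sigma')\leq\nu^{(k)}\big(\Psi(B_\rho\times\Sigma')\big)\leq c_\rho e^{C\rho N}\hat\nu(\Sigma').
\end{equation}

To prove (1), take $\Sigma'=\Sigma\cap\{z\in\mathcal{W}\}$. For small $\rho$, independent of $k$, the tube $\Psi(B_\rho\times\Sigma')$ lies in $\{z\in\mathcal{W}'\}$. The concavity of $\log\det$ gives $\det Q_x\geq\det\Theta_{\delta_N(x)}$. Also $\det\Theta_{\delta_N(x)}\geq c\det\Theta_{\delta_N(\sigma x)}$ for $\sigma\in\exp(iB_1)$, because $\sigma^*\omega\leq C\omega$ and $\mathrm{Ad}\,\sigma^{-1}$ is bounded. Therefore
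\begin{equation*}
\nu_0^{(k)}(z\in\mathcal{W})\leq Cc_\rho^{-1}e^{C\rho N}\int_{\{z\in\mathcal{W}'\}}(\det\Theta_{\delta_N})^{-1}D^{-1/k}\,d\nu^{\otimes N}.
\end{equation*}
By H\"older's inequality, and letting $\rho\to0$, it suffices to show that $\int(\det\Theta_{\delta_N})^{-q}d\nu^{\otimes N}$ is bounded for large $N$, for each fixed $q$. Let
\begin{equation*}
\vartheta(y_1,\dots,y_d)=\det\big(\Theta_{\delta_{y_1}}+\dots+\Theta_{\delta_{y_d}}\big).
\end{equation*}
No nonzero element of $\mathrm{Lie}(G)$ vanishes at $d$ general points, so $\vartheta\not\equiv0$. Locally $\vartheta$ is comparable to a sum of squared moduli of holomorphic functions, so $\vartheta^{-\epsilon}\in L^1(\nu^{\otimes d})$ for some $\epsilon>0$. Form $b=\lfloor N/d\rfloor$ disjoint groups of $d$ points from $x$. By the concavity of $\log\det$, the determinant $\det\Theta_{\delta_N}$ is at least a positive constant times the geometric mean of the values of $\vartheta$ on these groups. When $q/b\leq\epsilon$, Jensen's inequality gives the required bound:
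\begin{equation*}
\int(\det\Theta_{\delta_N})^{-q}d\nu^{\otimes N}\leq C\Big(\int\vartheta^{-q/b}d\nu^{\otimes d}\Big)^b\leq C\Big(\int\vartheta^{-\epsilon}d\nu^{\otimes d}\Big)^{q/\epsilon}.
\end{equation*}

To prove (2) we may assume $\Ent(\mu)<\infty$, and shrink $U$ so that $\Theta>0$ on $U$. By~(\ref{KN}), $\int u_{\exp(i\zeta)}d\mu>0$ for $\zeta\neq0$. So for each small $\rho$ there is an open neighbourhood $U'$ of $\mu$ such that every $\mu'\in U'$ satisfies
\begin{equation*}
\int u_{\exp(i\zeta)}d\mu'>0\ \text{ for }|\zeta|=\rho,\qquad\exp(i\zeta)_*\mu'\in U\ \text{ for }|\zeta|\leq\rho.
\end{equation*}
The function $\zeta\mapsto\int u_{\exp(i\zeta)}d\mu'$ then has an interior minimum in $B_\rho$, at which $\exp(i\zeta)_*\mu'\in\cP_0$. Hence, up to a null set, $\{\delta_N\in U'\}$ is contained in the tube over $\Sigma\cap\{\delta_N\in U\}$. Now apply~(\ref{tube}), the inequality $\hat\nu\leq C\nu_0^{(k)}$, and the lower bound for $\nu^{(k)}$. Letting $\rho\to0$ proves (2).
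\end{proof}

\begin{remark}
Both estimates were in fact proved for $\hat\nu$ as well. Thus Theorem~\ref{main} also holds if the zero level is given the measure coming from the quotient by $G$.
\end{remark}

\subsection{Convergence}
We now complete the proof of Theorem~\ref{main}. The first assertion is Lemma~\ref{unique}. Let $\mu\in\cP_0$ and $a<F(\mu)$. Combining Lemma~\ref{local}(1), Proposition~\ref{upper} with $1<\gamma<\gamma'$, and Proposition~\ref{reduce}(1), we find a neighbourhood $U$ of $\mu$ with
\begin{equation*}
\limsup\frac1N\log\nu_0^{(k)}(\delta_N\in U)\leq-a.
\end{equation*}
Since $\cP_0$ is compact, this gives the large deviation upper bound for $(\delta_N)_*\nu_0^{(k)}$ on all closed sets, with rate function $F$. The lower bound on open sets is Proposition~\ref{reduce}(2). Applying both to $\cP_0$ shows that $N^{-1}\log Z_k\to-\min_{\cP_0}F$. By Lemmas~\ref{minseq} and~\ref{unique}, this minimum equals $\inf_{\cP}F$ and is attained only at $\mu_*$. This proves (1).

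Given $\eta>0$, take $\cC$ and $a>F(\mu_*)$ from Lemma~\ref{local}(2), and apply Proposition~\ref{upper} with $\cU=\{u:\dist(u,v_*)\geq2\eta\}$. By Proposition~\ref{reduce}(1), for a smaller neighbourhood $U$ of $\mu_*$,
\begin{equation*}
\limsup\frac1N\log\mathbb{P}_k\big(\delta_N\in U,\ \dist(u_x,v_*)\geq3\eta\big)\leq F(\mu_*)-a<0.
\end{equation*}
As $\mathbb{P}_k(\delta_N\notin U)\to0$, we conclude that $u_x\to v_*$ in probability. The functions $u_x$ lie in a fixed compact subset of $L^1(\nu)$ and are uniformly bounded above. So their average $v_k$ is $\omega$-psh and converges to $v_*$. This proves (2).

Suppose finally that $G$ is trivial. The conditional law of $x_N$, given the other points, is then $\mu_{u_x}$. Hence
\begin{equation*}
\rho_k=\int\frac{e^{-u_x}}{\int e^{-u_x}d\nu}\,d\mathbb{P}_k(x).
\end{equation*}
If psh functions converge in $L^1$ to a bounded function, their negative exponentials converge in every $L^p_{loc}$, by the theorem of Demailly and Koll\'ar \cite{DK}. Applying this on $\tilde X$, we see from (2) that the integrand converges in probability to the density of $\mu_*$, in the norm of $L^1(\nu)$. It has norm one, so $\rho_k$ converges in $L^1(\nu)$ as well. With probability at least $1/2$ the denominator is at most $C$, while always $u_x\leq C$. Thus $\rho_k\geq c$, and (3) follows. \qed

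\section{Proof of Theorem~\ref{sasaki}}

We first recall how a Sasaki-Einstein metric is described by a $g$-soliton. This correspondence is due to Apostolov, Calderbank, Jubert and Lahdili \cite{AC,AJL}; see also \cite{Li}. Let $\hat T$ be the closure of the Reeb flow. The cone $Y$ carries a nowhere vanishing, possibly multivalued, holomorphic volume form $\Omega$, which is an eigenvector of $\hat T$ and has weight $n+1$ under $\xi$. Write $dV_Y$ for the associated measure. Choose a quasi-regular Reeb field $\chi\in\mathrm{Lie}(\hat T)$ under which $\Omega$ also has weight $n+1$. If $\xi$ is quasi-regular then $\chi=\xi$. The quotient of $Y\setminus\{0\}$ by the $\mathbb{C}^*$-action generated by $\chi$ is a Fano orbifold, which we view as a log Fano pair $(X,\Delta)$. Let $T$ be the quotient of $\hat T$ by the circle generated by $\chi$.

For $k_0$ sufficiently divisible, the map $s\mapsto s\,\Omega^{-k}$ identifies the functions on $Y$ of $\chi$-weight $(n+1)k$ with $R_k$. The $\xi$-weight of $R_{k,\alpha}$ is $(n+1)k\,\ell(\alpha/k)$, where $\ell$ is an affine function, positive on the moment polytope. We set $g=\ell^{-n-2}$. A metric $he^{-v}$ corresponds to a function $\varphi_v$ on $Y\setminus\{0\}$, such that the squared norm of $s$ is $|s|^2e^{-k\varphi_v}$. Its unit circle bundle is $S_v=\{\varphi_v=0\}$.

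Let $v$ be the potential for which $S_v$ is the given Sasaki-Einstein link. The contact forms on $S_v$ with Reeb fields $\chi$ and $\xi$ are related by $\eta_\xi=\eta_\chi/\eta_\chi(\xi)$, and $\eta_\chi(\xi)=\ell(m_v^T)$. Thus on $S_v$
\begin{equation*}
\eta_\xi\wedge(d\eta_\xi)^n=\ell(m_v^T)^{-n-1}\eta_\chi\wedge(d\eta_\chi)^n,\qquad\iota_{J\xi}dV_Y=\ell(m_v^T)\,\iota_{J\chi}dV_Y.
\end{equation*}
The Ricci-flat equation says that the two left hand sides are proportional. The measure $|\iota_{J\chi}dV_Y|$ descends to a multiple of $e^{-v}\nu$, so $v$ is a $g$-soliton and Theorem~\ref{main} applies. The vector fields in $\mathrm{Lie}(G)$ lift to $\hat T$-invariant vector fields on $Y$, and adding a constant to $v$ amounts to flowing along $J\chi$. Hence, by Theorem~\ref{known}, $S_{v_*}$ is the image of $S_v$ under an automorphism of $(Y,\xi)$. Let $r$ be the corresponding radial function, so that $S_{v_*}=\{r=1\}$.

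Up to a constant, each $\varphi_{u_x}$ has the form $k^{-1}\log\sum|t_i|^2$ with weight vectors $t_i\in R_k$. Along the dilation flow of $\xi$ it is therefore either identically $-\infty$, or increasing with slope between $2(n+1)\min\ell$ and $2(n+1)\max\ell$. The same is true of the average $\varphi_{v_k}$. So $r_k$ is well defined, if we give it the value $0$ where $\varphi_{v_k}=-\infty$. On $\{r=1\}$ we have $\varphi_{v_k}=v_k-v_*$. There $\log r_k$ has the same sign as $v_k-v_*$, and
\begin{equation*}
|\log r_k|\leq C|v_k-v_*|.
\end{equation*}
By Theorem~\ref{main}(2), $r_k\to1$ in measure on the link. Since $v_k-v_*\leq C$, the functions $r_k$ are uniformly bounded there. By homogeneity $r_k\to r$ in $L^p_{loc}(Y)$.

If $\mathrm{Aut}(Y,\xi)$ is one-dimensional, then $\xi$ is quasi-regular and $T$ and $G$ are trivial. The ensemble of \cite{BCP} in degree $(n+1)k$ is the lift of $\mathbb{P}_k$ to $S^N$ which is invariant under the Reeb circle in each variable. The normalized Sasaki-Einstein volume form is the invariant lift of $\mu_*$. Given their projections to $X$, the points are independent and uniformly distributed on their fibres. So the empirical measures converge, by Theorem~\ref{main}(1) and Chebyshev's inequality. The one-point measures converge by Theorem~\ref{main}(3). The radial functions which they define are a fixed multiple of $(e^{\varphi_0}/\rho_k)^{1/(2n+2)}$. By Theorem~\ref{main}(3) again, these are locally uniformly bounded and converge locally in measure to a multiple of $e^{\varphi_{v_*}/(2n+2)}=r$. This completes the proof. \qed

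\end{document}
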